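\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pdeg}{\operatorname{pardeg}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ths}{\theta^{\mathrm s}}
\newcommand{\thn}{\theta^{\mathrm n}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
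\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}

\title{Large Higgs Field Limits over Non-Reduced Spectral Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the spectral curve is smooth, the solutions of Hitchin's equation along a ray $(E,t\theta)$ tend to a flat limiting configuration. We consider arbitrary spectral curves, and in particular non-reduced ones, for which the limits are non-abelian and were in general known to exist only along subsequences. We prove that the whole ray converges away from the discriminant. On a cover which splits the eigenvalues, the limit is the Jordan--H\"older graded object of a parabolic system of Hodge bundles, obtained from $(E,\theta)$ by minimizing an explicit algebraic energy.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a connected compact Riemann surface, and let $(E,\theta)$ be a stable Higgs bundle of rank $r$ and degree zero on $X$. Choose a nonempty finite set $D\subset X$ such that the number of distinct eigenvalues of $\theta$ is constant on $U=X\setminus D$. Over $U$, let $\theta=\ths+\thn$ be the Jordan decomposition into semisimple and nilpotent parts. We call $(E,\theta)$ \emph{split} if its distinct eigenvalues are single-valued holomorphic one-forms $\phi_1,\dots,\phi_p$. In that case $\ths=\sum_i\phi_i\pi_i$, where $\pi_i$ is the projection onto the generalized eigenbundle $E_i\subset E|_U$. The spectral curve is non-reduced exactly when some $E_i$ has rank greater than one.

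We first attach an algebraic object to a split Higgs bundle. Let $F=(F^b)_{b\in\mathbb R}$ be a decreasing, left-continuous filtration of $E$ by subbundles, equal to $E$ for $b\ll0$ and to $0$ for $b\gg0$. We call $F$ \emph{admissible} if, over $U$,
\[
 \pi_iF^b\subset F^b,\qquad \thn F^b\subset F^{b+1}\otimes K_X .
\]
With $\gr^b=F^b/F^{>b}$, put $|F|^2=\sum_b b^2\rank\gr^b$ and $\deg F=\sum_b b\deg\gr^b$.

For $P\in D$, let $V_P$ be the space of germs of meromorphic sections of $E$ at $P$. A \emph{norm} on $V_P$ is a function $w$ for which there is a basis $(e_\mu)$, called orthogonal, with
\[
 w\Bigl(\sum_\mu g_\mu e_\mu\Bigr)=\min_\mu\bigl(\ord_Pg_\mu+w(e_\mu)\bigr).
\]
The order of vanishing of a section of $E$ is a norm, denoted by $w_0$. Any two norms have a common orthogonal basis, and their distance is given by $d(w,w')^2=\sum_\mu(w(e_\mu)-w'(e_\mu))^2$. A norm induces norms on subquotients and determinants. We set
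\[
 \langle F,w\rangle=\sum_b b\,w(\varepsilon_b),
\]
where $\varepsilon_b$ generates $\det\gr^b$ at $P$. An endomorphism $Z$ has \emph{$w$-order at least $c$} if $w(Zv)\geq w(v)+c$ for all $v$.

In a coordinate $z$ centered at $P$, write $\theta=f\,dz/z$ and $\phi_i=\lambda_i\,dz/z$. Fix an integer $m\geq1$ with $\ord_P(\lambda_i-\lambda_{i'})\leq m$ for all $P\in D$ and $i\neq i'$. For $0\leq j<m$ let $\lambda_i^{(j)}$ be the Taylor polynomial of $\lambda_i$ of degree $j$, and let $\lambda_i^{(m)}=\lambda_i$. Put $f_j=\sum_i\lambda_i^{(j)}\pi_i$, so that $f_0=0$. A chain of norms $w_{P,1},\dots,w_{P,m}$ on $V_P$ is \emph{admissible} if, for each $j$, the projections onto the eigenspaces of $f_j$ have $w_{P,j}$-order at least $0$, and $f-f_j$ has $w_{P,j}$-order at least $j$. With $w_{P,0}=w_0$, the \emph{energy} of admissible data is
\begin{equation}\label{eq:energy}
 \cE(F,w)=\sum_{P\in D}\Bigl(\sum_{j=1}^m d(w_{P,j-1},w_{P,j})^2
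 -2\langle F,w_{P,m}\rangle+m|F|^2\Bigr)-2\deg F .
\end{equation}
We show in Section~\ref{sec:algebra} that $\cE$ attains its minimum. For a minimizer, put
\begin{equation}\label{eq:G}
 \cG=\bigoplus_b\gr^b,\qquad
 \alpha_P=w_{P,m}-mb\ \text{ on }\gr^b,\qquad
 \psi=\gr\thn\colon\gr^b\to\gr^{b+1}\otimes K_X .
\end{equation}
The norms $\alpha_P$ make $(\cG,\psi)$ a parabolic Higgs bundle on $(X,D)$, and it turns out to be semistable of degree zero. Its stable factors $\cQ_a$ are systems of Hodge bundles, each coming from one eigenbundle $E_{i(a)}$. We denote by $\Gr(E,\theta)$ the bundle $\cQ=\bigoplus_a\cQ_a$ over $U$, with its harmonic metric $h_\infty$ and the triple $(\nabla_\infty,\Phi,\psi_\infty)$. Here $\nabla_\infty$ is the Chern connection, $\Phi=\bigoplus_a\phi_{i(a)}\id$, and $\psi_\infty$ is the Higgs field induced by $\psi$.

For $t>0$, consider Hitchin's equation
\begin{equation}\label{eq:hitchin}
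 K_t(h):=\ii\bigl(\Theta_h+t^2[\theta,\theta^{*h}]\bigr)=0 ,
\end{equation}
where $\Theta_h$ is the Chern curvature. By \cite{Hit87,Sim88} it has a solution $h_t$, which is unique once we require $\det h_t=\det h_1$. We study the triples
\[
 \mathbf c_t=(\nabla_{h_t},\ths,t\thn)\quad\text{on }(E|_U,h_t).
\]
We say that they \emph{converge} if they converge in $C^\infty_{\mathrm{loc}}(U)$ after being transported to a fixed Hermitian bundle by smooth isometries.

The limit $t\to\infty$ describes the ends of the Higgs moduli space. Mazzeo, Swoboda, Weiss and Witt \cite{MSWW16} determined it in rank two for smooth spectral curves. Mochizuki \cite{Moc16} proved that \eqref{eq:hitchin} decouples when the spectral curve is reduced, and found the limit for all reduced curves in rank two. In higher rank, convergence was proved for cyclic Higgs bundles by Collier and Li \cite{CL17} and for generic smooth spectral curves by Fredrickson \cite{Fre18}. Mochizuki and Szab\'o \cite{MS25} asked whether the limit is independent of the subsequence. They proved this for reduced spectral curves which are locally irreducible, and for reduced spectral curves in the presence of a non-degenerate symmetric pairing. For rates of convergence on singular fibers in rank two, we refer to \cite{HHL25}.

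In all these results the limit comes from a flat line bundle on the spectral curve. For non-reduced curves this fails. If $\theta$ is nilpotent, the limit exists by properness of the Hitchin map \cite{Sim94}. In general, Sagman and Smillie \cite{SS25} obtained limits along subsequences and showed that they come from nilpotent harmonic bundles on the reduced spectral curve. To our knowledge, it was not known whether these limits are unique, or which harmonic bundles occur.

Our main theorem answers both questions, with no hypothesis on the spectral curve:

\begin{theorem}\label{thm:main}
Let $(E,\theta)$ be a stable Higgs bundle of degree zero on $X$.
\begin{enumerate}
\item The triples $\mathbf c_t$ converge as $t\to\infty$, without passing to a subsequence.
\item If $(E,\theta)$ is split, the limit is isomorphic to $\Gr(E,\theta)$, for every minimizer of \eqref{eq:energy}. In particular, it is a direct sum of polarized complex variations of Hodge structure on $U$.
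\end{enumerate}
\end{theorem}

If $(E,\theta)$ is not split, its pullback to a finite Galois cover is a sum of split stable Higgs bundles, and part (2) identifies the pullback of the limit. We do not obtain a rate of convergence.

The method comes from the work of Jiang and Zhang \cite{JZ26} on the Yang--Mills--Higgs flow. They use the Higgs Donaldson functional to compare the flow with block-scaled metrics that are approximately critical only in $L^1$, and they absorb the $L^1$ errors with spectral test functions of linear growth. We carry this scheme over from large time to large Higgs field. Two new ingredients are needed. The energy \eqref{eq:energy} replaces the Harder--Narasimhan filtration. Near $D$, where the solution changes its behavior at each radius $|z|=t^{-1/j}$, a one-sided comparison replaces local model solutions.

We also use ideas of Donaldson \cite{Don87}, Kempf \cite{Kem78}, Kempf--Ness \cite{KN79} and Boccardo--Gallou\"et \cite{BG89}, at places indicated below. The filtration $F$ is an analogue of Simpson's filtrations with semistable graded object \cite{Sim10}. Buildings were introduced into this subject, in a different role, in \cite{KNPS15}.

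\subsection*{Organization of the paper}

Section~\ref{sec:apriori} compares $h_t$ with other metrics and derives a priori bounds from the Donaldson functional. These give subsequential limits in Section~\ref{sec:compact}. In Section~\ref{sec:algebra} we minimize the energy and extract stability conditions from its first variation.

Section~\ref{sec:necks} turns the conditions on the norms into a convexity statement near $D$. Section~\ref{sec:proof} combines this with an approximate solution away from $D$ to identify the limit, and then removes the splitting assumption.

\section{The Donaldson functional and a priori estimates}\label{sec:apriori}

Until the last step of Section~\ref{sec:proof}, we assume that $(E,\theta)$ is split. We take $t$ large and put
\[
 T=t\log t,\qquad L=\log T .
\]
Positive constants $C$ and $c$ do not depend on $t$. Squared norms of one-forms are regarded as area forms, with $|g\,d\zeta|^2=|g\,d\bar\zeta|^2=|g|^2\ii\,d\zeta\wedge d\bar\zeta$. For Hermitian metrics $h$ and $k$, the function $\dist(h,k)=|\log(k^{-1}h)|_k$ is their pointwise distance in the symmetric space.

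For an endomorphism $A$ with eigenvalues $a_1,\dots,a_r$, set
\[
 N(A,h)=|A|_h^2-\sum_\mu|a_\mu|^2\geq0 .
\]
This is the squared norm of the strictly triangular part of a Schur form of $A$. It is additive over orthogonal direct sums and is unchanged when a scalar is added to $A$. The area form $N(\theta,h)$ is defined in the same way.

Let $k$ be a smooth metric on $E$ over an open set. Put
\begin{equation}\label{eq:Sa}
 S=\log(k^{-1}h_t),\qquad D''=\bar\partial+t\theta,\qquad
 \fa=e^{S/2}D''e^{-S/2}-D''.
\end{equation}
Since $e^{S/2}\colon(E,h_t)\to(E,k)$ is an isometry, $\fa$ is the difference of the two Higgs structures in a common unitary gauge. Matrix entries are taken in a $k$-unitary eigenbasis of $S$, with eigenvalues $S_1\leq\dots\leq S_r$. For a smooth increasing function $\gamma=\Gamma'$, define
\[
 R_\gamma=\sum_{\mu,\nu}\bigl(\gamma(S_\mu)-\gamma(S_\nu)\bigr)
 \coth\frac{S_\mu-S_\nu}{4}\;|\fa_{\mu\nu}|^2\geq0,
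\]
where the coefficient means $4\gamma'(S_\mu)$ if $S_\mu=S_\nu$. The next lemma is a form of Simpson's identities \cite[Lemma~3.1]{Sim88}.

\begin{lemma}\label{lem:identity}
We have
\begin{align}
 \ii\,\partial\bar\partial\tr\Gamma(S)&=\tr\bigl(\gamma(S)K_t(k)\bigr)+R_\gamma,\label{eq:identity}\\
 \tfrac12\ii\,\partial\bar\partial|S|^2&\geq\tr\bigl(S\,\ii\Theta_k\bigr)-t^2N(\theta,k).\label{eq:distance}
\end{align}
Moreover, almost everywhere,
\begin{equation}\label{eq:gradients}
 R_{\id}\geq4|\fa|^2,\qquad |dS_\mu|^2\leq C|\fa|^2,\qquad
 \gamma'(S_\mu)|dS_\mu|^2\leq CR_\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Write $\theta=g\,d\zeta$ locally and $\sigma=e^S$. The coefficient of $\ii\,d\zeta\wedge d\bar\zeta$ in $K_t(k)=K_t(k)-K_t(h_t)$ is
\[
 \partial_{\bar\zeta}(\sigma^{-1}\nabla_\zeta\sigma)
 +t^2\bigl[g,\,g^{*k}-\sigma^{-1}g^{*k}\sigma\bigr],
\]
where $\nabla$ is the Chern connection of $k$. Multiply by $\gamma(S)$, take the trace, and use $\tr(\gamma(S)\sigma^{-1}\nabla_\zeta\sigma)=\partial_\zeta\tr\Gamma(S)$. With $u=S_\mu-S_\nu$, this gives \eqref{eq:identity} with last term
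\[
 \sum_{\mu,\nu}\frac{(\gamma(S_\mu)-\gamma(S_\nu))(e^u-1)}{u^2}\,|(D''S)_{\mu\nu}|^2 .
\]
This equals $R_\gamma$, because $\fa_{\mu\nu}=u^{-1}(1-e^{u/2})(D''S)_{\mu\nu}$.

For $\gamma=\id$, the terms on the right of \eqref{eq:identity} which contain $g$ add up to
\[
 t^2\sum ue^u|g_{\mu\nu}|^2\geq t^2\sum(e^u-1)|g_{\mu\nu}|^2
 =t^2\bigl(N(g,h_t)-N(g,k)\bigr).
\]
This proves \eqref{eq:distance}. Finally, $u\coth(u/4)\geq4$. The function $S_\mu$ is locally Lipschitz, and its derivative in a real direction is an eigenvalue of the block of $\nabla S$ on the corresponding eigenspace. On that block $\fa^{0,1}=-\frac12\bar\partial S$. This gives \eqref{eq:gradients}.
\end{proof}

\begin{proposition}\label{prop:apriori}
We have
\[
 t^2\int_XN(\theta,h_t)\leq CL,\qquad \sup_X\dist(h_t,h_1)\leq CL .
\]
\end{proposition}

\begin{proof}
The Higgs Donaldson functional is
\[
 \cM_t(k_0,k_1)=\int_0^1\!\!\int_X\tr\bigl(k_v^{-1}\partial_vk_v\,K_t(k_v)\bigr)\,dv .
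\]
It is independent of the path $k_v$ and convex along geodesics \cite[Section~5]{Sim88}, so $h_t$ minimizes $\cM_t(h_1,\cdot)$. Also
\[
 \cM_t(k_0,k_1)=\cM_0(k_0,k_1)+t^2\int_X\bigl(N(\theta,k_1)-N(\theta,k_0)\bigr).
\]

Since the eigenvalues are single-valued, $E$ has a complete flag of $\theta$-invariant subbundles. Split it orthogonally for $h_1$. Let $k^\circ_t$ be obtained from $h_1$ by multiplying the metric on the $\mu$-th piece by $t^{2\mu}$, the first piece being the invariant line subbundle. This multiplies the off-diagonal entries of $\bar\partial_E$ and $\theta$ by at most $t^{-1}$. Hence $t^2N(\theta,k_t^\circ)$ is bounded, and so is the curvature along the geodesic from $h_1$ to $k_t^\circ$. In particular $\cM_0(h_1,k^\circ_t)\leq CL$. The inequality $\cM_t(h_1,h_t)\leq\cM_t(h_1,k_t^\circ)$ now gives
\begin{equation}\label{eq:compare}
 \cM_1(h_1,h_t)+(t^2-1)\int_XN(\theta,h_t)\leq CL .
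\end{equation}
Both terms are nonnegative, which proves the first bound.

For the second we argue as in \cite{Don87}. Write $h_t=h_1e^{S}$ and $D_1''=\bar\partial+\theta$, and use a fixed area form. Then
\[
 \cM_1(h_1,h_t)=\int_X\sum_{\mu,\nu}\frac{e^u-u-1}{u^2}|(D_1''S)_{\mu\nu}|^2
 \geq c\int_X\frac{|D_1''S|^2}{1+|S|}
 \geq\frac{c\,\|D_1''S\|_{L^1}^2}{1+\|S\|_{L^1}} .
\]
For self-adjoint $S$, the form $D_1''S$ controls $\nabla S$. As $S$ is trace-free and $(E,\theta)$ is simple, Rellich's theorem gives $\|S\|_{L^1}\leq C\|D_1''S\|_{L^1}$. Thus $\|S\|_{L^1}\leq CL$ by \eqref{eq:compare}.

Put $v=1+\dist(h_t,k_t^\circ)^2$. By \eqref{eq:distance}, $\Delta v\geq-Cv$. Therefore
\[
 \sup v\leq C\int v\leq C(\sup v)^{1/2}\int v^{1/2}\leq CL(\sup v)^{1/2},
\]
and the second bound follows.
\end{proof}

\section{Subsequential convergence away from the discriminant}\label{sec:compact}

The compactness statement of this section is due to Sagman and Smillie \cite{SS25}, and builds on estimates of Simpson \cite{Sim90} and Mochizuki \cite{Moc16}. We give a short proof from Proposition~\ref{prop:apriori}, since its ingredients are used again.

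\begin{lemma}\label{lem:resolvent}
Let $A$ be an endomorphism of an $r$-dimensional Hermitian space, and put $N=N(A)$. Suppose that its spectrum is divided into sets $I$ at mutual distance at least $c\in(0,1]$, and that each $I$ lies within distance $\varrho\leq1$ of a point $\lambda_I$. Let $\pi_I$ be the spectral projection and $p_I$ the orthogonal projection onto its image. Then
\[
 |\pi_I-p_I|+\Bigl|A-\sum_J\lambda_J\pi_J\Bigr|\leq C(r,c)\bigl(\varrho+N^{1/2}+N^{r/2}\bigr).
\]
\end{lemma}

\begin{proof}
Take a Schur form $A=A_0+A_1$, with $A_0$ diagonal, $A_1$ strictly upper triangular, and the eigenvalues in $I$ listed first. Then
\[
 (\zeta-A)^{-1}=\sum_{l<r}\bigl((\zeta-A_0)^{-1}A_1\bigr)^l(\zeta-A_0)^{-1}.
\]
Integrate this against $1$ and against $\zeta-\lambda_I$ over the boundary of the $c/3$-neighborhood of $I$. The terms with $l=0$ give $p_I$ and $(A_0-\lambda_I)p_I$. The others are bounded by powers of $|A_1|=N^{1/2}$.
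\end{proof}

Let $\theta=g\,d\zeta$ locally, and let $Z$ be a holomorphic endomorphism commuting with $g$. Equation \eqref{eq:hitchin} gives, for the metric $h_t$,
\begin{equation}\label{eq:bochner}
 \partial_\zeta\partial_{\bar\zeta}|Z|^2\geq t^2|[g^*,Z]|^2,\qquad
 \partial_\zeta\partial_{\bar\zeta}\log|Z|^2\geq t^2\frac{|[g^*,Z]|^2}{|Z|^2}.
\end{equation}
In particular $\log|Z|^2$ and $\log(1+|Z|^2)$ are subharmonic.

\begin{proposition}\label{prop:compact}
On each compact subset of $U$,
\begin{equation}\label{eq:decouple}
 |\pi_i-\pi_i^{*h_t}|_{h_t}\leq Ce^{-ct},\qquad t|\thn|_{h_t}\leq C .
\end{equation}
Every sequence $t_n\to\infty$ has a subsequence along which $\mathbf c_t$ converges.
\end{proposition}

\begin{proof}
We work on a coordinate disc in $U$, which we shrink finitely many times. Write $g=g^{\mathrm s}+g^{\mathrm n}$. Let $p_i$ be the orthogonal projection onto $E_i$ and $\rho_i=\pi_i-p_i$. Then $|\pi_i|^2=\rank E_i+|\rho_i|^2$. By Lemma~\ref{lem:resolvent}, the nonnegative subharmonic functions $\log(|\pi_i|^2/\rank E_i)$ and $\log(1+|g^{\mathrm n}|^2)$ are at most $CN(g,h_t)$. Proposition~\ref{prop:apriori} and the mean value inequality show that $\rho_i$ and $g^{\mathrm n}$ tend to zero uniformly.

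It follows that $\operatorname{ad}g$ has a uniformly bounded inverse on the space of $Z$ with $Z=\pi_iZ(1-\pi_i)$. This space contains $\rho_i$, so $\rho_i=[g,Z]$ with $|Z|\leq C|\rho_i|$. Hence
\[
 |\rho_i|^2=\langle\pi_i,[g,Z]\rangle=\langle[g^*,\pi_i],Z\rangle\leq C|[g^*,\pi_i]|\,|\rho_i| .
\]
By \eqref{eq:bochner}, $\Delta|\rho_i|^2\geq ct^2|\rho_i|^2$. The maximum principle gives the first bound in \eqref{eq:decouple}.

Consequently $[g^*,g^{\mathrm n}]=[g^{\mathrm n*},g^{\mathrm n}]+O(e^{-ct})|g^{\mathrm n}|$. A nilpotent matrix satisfies $|[g^{\mathrm n*},g^{\mathrm n}]|\geq c|g^{\mathrm n}|^2$. Thus $\Delta\log|tg^{\mathrm n}|^2\geq c|tg^{\mathrm n}|^2-C$, and Ahlfors' lemma gives the second bound.

Put $\psi_t=t\thn$. The curvature $\Theta_{h_t}$ is $-[\psi_t,\psi_t^*]$ plus a term linear in the $\pi_i-\pi_i^*$, whose coefficients are polynomials in $t$, $\pi_i$, $\psi_t$ and $\psi_t^*$. So it is locally bounded, and \cite{Uhl82} provides local Coulomb gauges with connection forms bounded in $W^{1,4}$. Suppose they are bounded in $W^{l,4}$. The holomorphic sections $\pi_i$ and $\psi_t$ are then bounded in $W^{l+1,4}$, and by interpolation $\pi_i-\pi_i^*$ is exponentially small in $W^{l,4}$. So the curvature is bounded in $W^{l,4}$, and the connection forms are bounded in $W^{l+1,4}$.

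We obtain bounds of all orders, also for the transition functions. The usual patching argument gives a subsequence converging on an exhaustion of $U$ by complements of discs. Isometries over such a set extend to $U$, which retracts onto it.
\end{proof}

\section{The minimizing filtration and its graded Higgs bundle}\label{sec:algebra}

We recall the following facts about norms \cite{BT84,Par00}.
\begin{enumerate}
\item[(N1)] Two norms have a common orthogonal basis, and a norm has an orthogonal basis adapted to any given flag. If the data are compatible with a direct sum decomposition, the basis can be taken in the summands. The function $d$ is a metric, and the affine segments in a common orthogonal basis are its geodesics.
\item[(N2)] The balls $\{w\geq c\}$ form a decreasing chain of lattices $(\Lambda_l)_{l\in\mathbb Z}$ with $\Lambda_{l+q}=z\Lambda_l$ for some $q$. The norm is determined by this chain and its increasing values $c_l$, with $c_{l+q}=c_l+1$. Any nondecreasing values with this periodicity define a norm on the same chain, and every $w$-orthogonal basis is orthogonal for it.
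\end{enumerate}
In an orthogonal basis, $Z$ has $w$-order at least $c$ if and only if
\begin{equation}\label{eq:order}
 \ord Z_{\mu\nu}+w(e_\mu)-w(e_\nu)\geq c\quad\text{for all }\mu,\nu .
\end{equation}
If the basis is also adapted to $F$, with weights $b_\mu$, then $\langle F,w\rangle=\sum b_\mu w(e_\mu)+\text{const}$ for all norms orthogonal in that basis. Subdividing the segment from $w_0$ to $w$ into pieces with constant chain, we get
\begin{equation}\label{eq:lipschitz}
 |\langle F,w\rangle|\leq|F|\,d(w_0,w).
\end{equation}

\begin{proposition}\label{prop:exist}
The energy $\cE$ attains its minimum on admissible data.
\end{proposition}

\begin{proof}
Admissible data exist. Filter $E$ by the kernels of the powers of $\thn$, with consecutive integer weights. For the norms, take a basis subordinate to the $E_i$ in which $f$ is triangular, and give it widely separated values.

Since $\deg E=0$, adding $c$ to all weights of $F$ and $jc$ to every $w_{P,j}$ leaves $\cE$ unchanged. So we may assume $\sum b\rank\gr^b=0$. Write $F$ as a flag $F_1\subsetneq\dots\subsetneq F_{l_0}=E$ with weights $b_1>\dots>b_{l_0}$. Each $F_l$ is $\theta$-invariant, so $\deg F_l\leq-1$ for $l<l_0$. With $\rho_P^2=\sum_jd(w_{P,j-1},w_{P,j})^2$, inequality \eqref{eq:lipschitz} gives
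\begin{equation}\label{eq:coercive}
 \cE\geq\sum_P\bigl(\rho_P-\sqrt m\,|F|\bigr)^2+2\sum_{l<l_0}(b_l-b_{l+1})|\deg F_l| .
\end{equation}
Along a minimizing sequence, the weights and all the distances are therefore bounded.

We now use Kempf's finiteness argument \cite{Kem78}. Index each lattice chain so that $c_0$ is its least nonnegative value. In a common orthogonal basis, $d(w_{P,j-1},w_{P,j})^2$ is a sum of $r$ squares of differences between values of the two chains, with bounded indices. In an adapted basis, $\langle F,w_{P,m}\rangle$ is a sum of products of weights and values, plus an integer combination of the weights. These integers are bounded, by \eqref{eq:lipschitz} applied to two-step filtrations.

Pass to a subsequence along which the following are constant: the periods, indices and integers just described; the ranks of the $F_l$; and, for each $l$, the least $l'$ with $\thn F_l\subset F_{l'}\otimes K_X$. Assume also that the weights and values converge, and that each $\deg F_l$ is constant or tends to $-\infty$. In the latter case $b_l-b_{l+1}\to0$ by \eqref{eq:coercive}. Along this subsequence, $\cE+2\deg F$ is a fixed polynomial in the weights and values.

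Take the flag and the lattice chains of one term of the subsequence, and give them the limiting weights and values. The resulting norms are admissible, because admissibility says that certain endomorphisms preserve every lattice of the chain. The filtration is admissible, because the inequalities $b_{l'}\geq b_l+1$ are closed. Each term $-2(b_l-b_{l+1})\deg F_l$ either converges to its new value, or is nonnegative and has new value zero. So the new data minimize $\cE$.
\end{proof}

Fix a minimizer from now on. We first vary $F$, and then the norms.

\subsection{Variation of the filtration}

A parabolic bundle on $(X,D)$ is a vector bundle on $X$, up to modifications at $D$, with a norm $\alpha_P$ on its meromorphic germs at each $P\in D$. Its degree is
\[
 \pdeg=\sum_{x\in U}\ord_x\sigma+\sum_{P\in D}\alpha_P(\sigma),
\]
for any nonzero meromorphic section $\sigma$ of the determinant. The coefficient of $dz/z$ in a Higgs field is required to have $\alpha_P$-order at least zero. This holds for \eqref{eq:G}, because $f-f_m$ has $w_{P,m}$-order at least $m$.

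We use the following theorem of Simpson \cite[Main Theorem and Sections~4--7]{Sim90}. A stable parabolic Higgs bundle of degree zero has a harmonic metric $h$ over $U$ inducing its parabolic structure, unique up to a positive constant. If $(e_\mu)$ is an $\alpha_P$-orthogonal basis, then near $P$
\begin{equation}\label{eq:simpson}
 \dist\bigl(h,\operatorname{diag}(|z|^{2\alpha_P(e_\mu)})\bigr)\leq C\log\bigl|\log|z|\bigr| .
\end{equation}

Call a subbundle of $\cG$ \emph{homogeneous} if it is the sum of its intersections with the bundles $\gr^bE_i$.

\begin{proposition}\label{prop:semistable}
There is a chain $0=\cG_0\subset\dots\subset\cG_{a_0}=\cG$ of homogeneous $\psi$-invariant subbundles whose quotients $\cQ_a=\bigoplus_b\cQ_a^b$ are stable of degree zero. Each $\cQ_a$ comes from a single $E_{i(a)}$, and the summands $\cQ_a^b$ are orthogonal for its harmonic metric.
\end{proposition}

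\begin{proof}
Let $\cG'=\bigoplus\cG'^b$ be homogeneous and $\psi$-invariant. For small $\epsilon>0$, refine $F$ by giving the weight $b+\epsilon$ to the inverse image of $\cG'^b$ in $F^b$. The new filtration $F_\epsilon$ is admissible. By \eqref{eq:energy} and \eqref{eq:G},
\[
 \cE(F_\epsilon,w)-\cE(F,w)=-2\epsilon\pdeg\cG'+O(\epsilon^2).
\]
Hence $\pdeg\cG'\leq0$. For $\cG'=\cG$ either sign of $\epsilon$ is allowed, so $\pdeg\cG=0$.

Choose a maximal chain of homogeneous invariant subbundles of degree zero. Every nonzero proper homogeneous invariant subbundle of $\cQ_a$ then has negative degree. So $\cQ_a$ has no homogeneous invariant splitting. It therefore involves only one index $i$, and only one class of weights modulo $\mathbb Z$.

Let $\mathcal H\subset\cQ_a$ be any nonzero proper invariant subbundle. Filter it by its intersections with $\bigoplus_{b'\geq b}\cQ_a^{b'}$. The graded pieces inject into the $\cQ_a^b$ as parabolic sheaves. Their saturations form a homogeneous invariant subbundle of the same rank, whose degree is at least $\pdeg\mathcal H$. Thus $\cQ_a$ is stable.

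The automorphism equal to $e^{\ii\vartheta b}$ on $\cQ_a^b$ multiplies the Higgs field by $e^{\ii\vartheta}$, which does not change Hitchin's equation. By uniqueness of the harmonic metric it is an isometry for every real $\vartheta$. This proves the orthogonality.
\end{proof}

Thus each $\cQ_a$ is a polarized complex variation of Hodge structure on $U$ \cite[Section~8]{Sim88}.

\subsection{Variation of the norms}\label{ss:norms}

Fix $P\in D$ and omit it from the notation. Choose a $w_m$-orthogonal basis adapted to $F$ and subordinate to the $E_i$, with weights $b_\mu$. Define a further norm, orthogonal in this basis, by $w_{m+1}(e_\mu)=w_m(e_\mu)+b_\mu$.

Fix $1\leq j\leq m$ and put $w=w_j$. Let $\pi_I$ be the projections onto the eigenspaces of $f_j$, and put $Y=z^{-j}(f-f_j)$. Choose a $w$-orthogonal basis $(e_\mu)$ in these eigenspaces, with $c_\mu=w(e_\mu)\in[0,1)$. The complex vector space
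\[
 W=\bigoplus_{c\in[0,1)}\{w\geq c\}/\{w>c\}=\bigoplus_{c,I}W_{c,I}
\]
is identified with the complex span of the $e_\mu$. The endomorphism $Y$ induces $\bar Y\in\operatorname{End}W$, which preserves each $W_{c,I}$.

Another norm $w'$ defines a filtration of $W$, compatible with the grading by $c$. To obtain it, take a common orthogonal basis with $w$-values in $[0,1)$, and give the class of a basis vector $e$ the weight $w'(e)-w(e)$. By \eqref{eq:order}, this does not depend on the basis. Let $\xi^\pm$ be the filtrations defined by $w_{j\pm1}$. Then $\xi^+$ is compatible with the eigenspaces of $f_j$, and $\xi^-$ with those of $f_{j-1}$.

Given a Hermitian metric $q$ on $W$, let $B_\pm$ be the self-adjoint operator which equals $v$ on the orthogonal complement of $(\xi^\pm)^{>v}$ in $(\xi^\pm)^{\geq v}$.

\begin{lemma}\label{lem:KN}
For every $\epsilon>0$ there is a metric $q$, for which the $W_{c,I}$ are mutually orthogonal, such that
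\[
 \Bigl|\sum_I\pi_I(B_++B_-)\pi_I+[\bar Y,\bar Y^{*q}]\Bigr|_q\leq\epsilon .
\]
\end{lemma}

\begin{proof}
On the symmetric space of metrics for which the $W_{c,I}$ are orthogonal, consider the function of Kempf--Ness type \cite{KN79}
\[
 \mathcal F(q)=\sum_\pm\sum_v v\log\det\bigl(q|_{\gr^v\xi^\pm}\bigr)+|\bar Y|_q^2 .
\]
It is geodesically convex, and its gradient is the operator in the statement. We claim that its asymptotic slope along every ray $q_*e^{-s\eta}$ is nonnegative. Granting this, $\mathcal F+\epsilon\dist(q_*,\cdot)$ is convex and tends to infinity along every ray from $q_*$. It therefore has a minimum, and there $|\nabla\mathcal F|\leq\epsilon$.

Regard $\eta$ as a decreasing filtration of $W$. If $\bar Y$ does not preserve it, then $|\bar Y|^2$ grows exponentially along the ray and the slope is infinite. Otherwise the slope is $-\langle\xi^+,\eta\rangle-\langle\xi^-,\eta\rangle$, where $\langle\xi,\eta\rangle=\sum\xi_\mu\eta_\mu$ in a basis splitting both filtrations.

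In this second case, make a constant change of basis within each $W_{c,I}$ to diagonalize $\eta$, and put $w^s(e_\mu)=c_\mu+s\eta_\mu$. By \eqref{eq:order}, $w^s$ is an admissible replacement for $w_j$ for small $s\geq0$. The norms $w^s$ with small $s>0$ have one lattice chain, which contains that of $w$. By (N1) and (N2), they are all orthogonal in one basis which is also orthogonal for $w_{j-1}$. Computing in this basis gives
\[
 \frac{d}{ds}\Big|_{s=0}d(w^s,w_{j-1})^2=-2\langle\xi^-,\eta\rangle .
\]
In the same way, $-2\langle\xi^+,\eta\rangle$ is the derivative of $d(w^s,w_{j+1})^2$ if $j<m$, and of $-2\langle F,w^s\rangle$ if $j=m$. So the slope is half the derivative of $\cE$ at a minimizer, and the claim follows.
\end{proof}

\begin{remark}
As a check, let $r=p=2$ and $\ord_P(\lambda_1-\lambda_2)=m$. Let $e_1,e_2$ generate the eigenline subbundles, with $\ell=\ord_P(e_1\wedge e_2)$, and let their weights be $b\geq0$ and $-b$. The optimal chain is equally spaced. With $x_i=w_m(e_i)$ we have $d(w_0,w_m)^2=x_1^2+x_2^2-2\ell\min(x_1,x_2)+\ell^2$. Minimizing gives $\alpha(e_2)=\min\{\ell,\ \ell/2+mb\}$ and $\alpha(e_1)=\ell-\alpha(e_2)$, which is the rule found in \cite{Moc16}.
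\end{remark}

\section{Convexity of the distance near the discriminant}\label{sec:necks}

We continue to work at one point $P\in D$. For $1\leq j\leq m+1$, choose a basis which is orthogonal for $w_{j-1}$ and $w_j$ and lies in the eigenspaces of $f_{j-1}$. For $j=1$ take a holomorphic frame of $E$, and for $j=m+1$ take the basis defining $w_{m+1}$. Interpolating affinely in these bases gives norms $w(\tau)$ with $w(j)=w_j$. The $j$-th basis is used on $[j-1,j]$ for $j\leq m$, and the last one on $[m,\infty)$.

On the $j$-th interval,
\begin{equation}\label{eq:neckorder}
 f-f_{j-1}\ \text{ has $w(\tau)$-order at least }\tau .
\end{equation}
Indeed, $f_j-f_{j-1}$ is a scalar of order at least $j$ on each eigenspace of $f_j$. So for $j\leq m$ the assertion holds at both endpoints, and \eqref{eq:order} is affine in $\tau$. On the last interval, use that $f-f_m$ has $w_m$-order at least $m$ and raises $F$ by one.

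On a small punctured disc write $z=e^{x+\ii y}$ and put $\tau=-L/x$, so that $|z|^\tau=T^{-1}$. Where $\tau$ lies in the $j$-th interval, let $\kappa_t$ be the metric for which the $j$-th basis is orthogonal and
\[
 |e_\mu|_{\kappa_t}=|z|^{w(\tau)(e_\mu)} .
\]
The logarithm of the right side is affine in $x$, so $\kappa_t$ is flat on each of these regions. By \eqref{eq:order}, replacing a basis by another fixed basis which is orthogonal for the same norms changes $\kappa_t$ by a bounded distance. The eigenspaces of $f_{j-1}$ are orthogonal for $\kappa_t$, so \eqref{eq:neckorder} gives
\begin{equation}\label{eq:Nsmall}
 t^2N(f,\kappa_t)\leq t^2|f-f_{j-1}|_{\kappa_t}^2\leq C(t/T)^2\longrightarrow0 .
\end{equation}

We have $\dist(\kappa_t,h_1)\leq CL$ on the whole punctured disc. For $\tau\leq1$ this holds because $\kappa_t$ is constant in a holomorphic frame, and for $\tau\geq1$ because $|x|\leq L$. By Proposition~\ref{prop:apriori}, the functions
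\[
 \delta_t(s)=\frac1{2\pi L^2}\int_{x=-sL}\dist(h_t,\kappa_t)^2\,dy,\qquad s>0,
\]
are uniformly bounded. We set $\delta_t(s)=0$ when the circle lies outside the disc. Changing $\kappa_t$ by a distance $o(L)$ changes $\delta_t$ by $o(1)$.

\begin{lemma}\label{lem:circle}
Let $1\leq j\leq m$, and let $Z$ be $Y$ or one of the $\pi_I$ of Section~\ref{ss:norms}. On the circle $x=x_j:=-L/j$ we have $\log(2+|Z|_{h_t})\leq C\log L$.
\end{lemma}

\begin{proof}
On the annulus $|x-x_j|\leq1$, apply Lemma~\ref{lem:resolvent} to $z^{-j}f$. Its eigenvalues on different eigenspaces of $f_j$ are at distance at least $c$, and those on one eigenspace are within $O(|z|)$ of the corresponding eigenvalue of $z^{-j}f_j$. Hence
\[
 \log(1+|Z|^2_{h_t})\leq C\log\bigl(2+T^2N(f,h_t)\bigr).
\]
The left side is subharmonic by \eqref{eq:bochner}. By Proposition~\ref{prop:apriori}, the integral of $T^2N(f,h_t)\,dx\,dy$ over the annulus is at most $CL^3$. The mean value inequality and Jensen's inequality give the bound.
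\end{proof}

\begin{proposition}\label{prop:convex}
Every weak-$*$ limit $\delta\in L^\infty(0,\infty)$ of the functions $\delta_t$, along a sequence $t\to\infty$, is convex and nonincreasing.
\end{proposition}

\begin{proof}
A bounded convex function on $(0,\infty)$ is nonincreasing, so it suffices to prove $\delta''\geq0$ in the sense of distributions. Away from the points $s=1/j$, $1\leq j\leq m$, this follows by averaging \eqref{eq:distance} over circles and using \eqref{eq:Nsmall}.

\smallskip\noindent\emph{The local metric.}
Fix $j$ and $\epsilon>0$, and let $q$ be given by Lemma~\ref{lem:KN}. In the basis $(e_\mu)$ of Section~\ref{ss:norms}, let $k$ be the metric with Gram matrix
\[
 \mathsf K=|z|^{2\mathsf C}\,q\,\exp\bigl(-2j|x-x_j|B_\pm\bigr),\qquad
 \mathsf C=\operatorname{diag}(c_\mu),
\]
where $\pm$ is the sign of $x-x_j$. The matrix $\mathsf C$ commutes with $q$ and $B_\pm$. So $k$ is continuous, and it is flat on each side of the circle $x=x_j$.

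Choose a $q$-orthonormal basis of common eigenvectors of $\mathsf C$ and $B_\pm$. It is $k$-orthogonal on the corresponding side. Since $x|\tau-j|=-j|x-x_j|$, its vectors have lengths $|z|^{c_\mu+|\tau-j|\xi^\pm_\mu}$. Compare it with the basis defining $\kappa_t$ on that side, normalized to have $w_j$-values in $[0,1)$. Both are $w_j$-orthogonal and split $\xi^\pm$. Hence each entry of the transition matrix, or of its inverse, satisfies \eqref{eq:order} for $w_j$ with $c=0$, and equality forces $\xi_\mu^\pm\geq\xi_\nu^\pm$. These inequalities persist for $w(\tau)$ when $\tau$ is close to $j$ on the given side. Thus $\dist(k,\kappa_t)\leq C_\epsilon$ for $s$ in a neighborhood of $1/j$ independent of $t$, and we may compute $\delta$ there using $k$.

The eigenspaces of $f_j$ are $k$-orthogonal for $x>x_j$, and those of $f_{j-1}$ are $k$-orthogonal for $x<x_j$. As in \eqref{eq:Nsmall}, it follows that $t^2N(f,k)\to0$ uniformly.

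\smallskip\noindent\emph{The jump of the derivative.}
Put $S=\log(k^{-1}h_t)$. If $\mathsf H$ is the Gram matrix of $h_t$, then on each side
\[
 \partial_x|S|^2=2\tr\bigl(S(\mathsf H^{-1}\partial_x\mathsf H-\mathsf K^{-1}\partial_x\mathsf K)\bigr).
\]
So $\partial_x|S|^2$ jumps by $4j\tr(S(B_++B_-))$ as $x$ increases through $x_j$.

On this circle the $\pi_I$ are $k$-self-adjoint, and \eqref{eq:order} shows that $|Y-\bar Y|_k\to0$. Split $B_++B_-$ into its block-diagonal and off-diagonal parts for the $\pi_I$. Lemma~\ref{lem:KN} gives
\begin{equation}\label{eq:jump}
 \tr\bigl(S(B_++B_-)\bigr)\geq-(\epsilon+o(1))|S|-\tr\bigl(S[Y,Y^{*k}]\bigr)-C_\epsilon\sum_I|[S,\pi_I]|_k .
\end{equation}
We estimate the last two terms in an eigenbasis of $S$, writing $u=S_\mu-S_\nu$. We have $|Y_{\mu\nu}|\leq\min\{C_\epsilon,\,e^{-u/2}|Y|_{h_t}\}$, and therefore
\[
 \tr\bigl(S[Y,Y^{*k}]\bigr)=\sum u\,|Y_{\mu\nu}|^2\leq C_\epsilon\log(2+|Y|_{h_t}).
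\]
As $\pi_I$ is $k$-self-adjoint, $|(\pi_I)_{\mu\nu}|\leq\min\{1,\,e^{-|u|/2}|\pi_I|_{h_t}\}$, and so
\[
 |[S,\pi_I]|_k\leq C\log(2+|\pi_I|_{h_t}).
\]
Both terms are $O(\log L)$ by Lemma~\ref{lem:circle}. Since $|S|\leq CL+C_\epsilon$, the right side of \eqref{eq:jump} is at least $-C\epsilon L-o(L)$, with $C$ independent of $\epsilon$.

Average over circles, use \eqref{eq:distance} on both sides of $x=x_j$, and substitute $x=-sL$. In the limit, $\delta''$ is bounded below near $1/j$ by $-C\epsilon$ times the Dirac mass at $1/j$. Let $\epsilon\to0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first build a metric from $\Gr(E,\theta)$ by block scaling. The inverse images of the bundles $\cG_a^b$ in $F^b$ form a flag in $E$, preserved by the $\pi_i$, with quotients $\cQ_a^b$. At each $P\in D$, choose a $w_{P,m}$-orthogonal basis adapted to this flag and subordinate to the $E_i$. It splits the flag holomorphically on a punctured disc. A partition of unity gives a smooth splitting $\iota\colon\cQ\to E|_U$ which agrees with these near $D$ and maps $\cQ_a$ into $E_{i(a)}$. Put
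\[
 \iota_t=\iota\circ\bigoplus_{a,b}t^{b}e^{-a\sqrt L}\,\id_{\cQ_a^b},
\]
and let $k_t$ be the metric for which $\iota_t\colon(\cQ,h_\infty)\to(E|_U,k_t)$ is an isometry. Let $X_t$ be the complement in $X$ of the discs $|z|<T^{-1/(2m)}$ around the points of $D$.

\begin{lemma}\label{lem:approx}
We have $\iota_t^{-1}\ths\iota_t=\Phi$, and
\[
 \iota_t^{-1}\bar\partial_E\,\iota_t\to\bar\partial_{\cQ},\qquad
 \iota_t^{-1}(t\thn)\iota_t\to\psi_\infty\qquad\text{in }C^\infty_{\mathrm{loc}}(U).
\]
Moreover $\int_{X_t}|K_t(k_t)|_{k_t}\to0$ and $\dist(h_t,k_t)\leq CL$ on $X_t$. On the part of $X_t$ near $D$, we have $\dist(k_t,\kappa_t)\leq C\sqrt L$.
\end{lemma}

\begin{proof}
The scaling multiplies a component from $\cQ_a^b$ to $\cQ_{a'}^{b'}$ by $t^{b-b'}e^{(a'-a)\sqrt L}$. The off-diagonal components of $\bar\partial_E$ have $b'>b$, or $b'=b$ and $a'<a$. The components of $\thn$ have $b'>b+1$, or $b'=b+1$ and $a'\leq a$. Those with $b'=b+1$ and $a'=a$ make up $\psi_\infty$. This proves the convergence.

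The $E_i$ are $k_t$-orthogonal, so $\ths$ does not contribute to $K_t(k_t)$. Since $h_\infty$ is harmonic, $K_t(k_t)\to0$ uniformly on compact subsets of $U$.

Near $P$ the splitting is holomorphic, and the only error comes from the Higgs field. Recall that $f-f_m$ has $w_m$-order at least $m$. By \eqref{eq:simpson}, the component of $t(f-f_m)$ from $\cQ_a^b$ to $\cQ_{a'}^{b'}$ has $k_t$-norm at most
\[
 L^C\,(t|z|^m)^{1-(b'-b)}\,e^{(a'-a)\sqrt L}\quad\text{on }X_t .
\]
There $t|z|^m\geq t^{1/3}$. So the components belonging to $\psi_\infty$ are at most $L^C$, and all others are at most $L^Ce^{-\sqrt L}$. The annulus has area $O(L)$ for $dx\,dy$, so the integral of $|K_t(k_t)|$ over it tends to zero.

On this annulus a basis vector $e$ of weight $b$ has $\kappa_t$-length $|z|^{w_m(e)-mb}T^{-b}$. Comparison with \eqref{eq:simpson} gives $\dist(k_t,\kappa_t)\leq C\sqrt L$. The bound for $\dist(h_t,k_t)$ then follows from Proposition~\ref{prop:apriori}.
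\end{proof}

Let $S$, $\fa$ and $R_\gamma$ be defined as in Section~\ref{sec:apriori}, with $k=k_t$. We do not claim that $S=o(L)$. What we prove is that $S$ is asymptotically invisible to the Higgs structure.

\begin{proposition}\label{prop:a}
As $t\to\infty$, we have $|\fa|_{k_t}\to0$ in $L^1_{\mathrm{loc}}(U)$.
\end{proposition}

\begin{proof}
Choose a smooth nonincreasing function $\chi(s)$, equal to $1$ for $s\leq1/(4m)$ and to $0$ for $s\geq1/(2m)$. Put $\chi_t=\chi(-x/L)$ near each point of $D$, and $\chi_t=1$ elsewhere. Then $\chi_t$ is supported in $X_t$, and $\int|d\chi_t|^2\leq C/L$.

\smallskip\noindent\emph{A quadratic test function.}
Multiply \eqref{eq:identity} for $\gamma=\id$ by $\chi_t$ and integrate by parts. By Lemma~\ref{lem:approx},
\[
 \frac1L\int\chi_tR_{\id}=\frac\pi2\sum_{P\in D}\int_0^\infty\chi''\,\delta_{P,t}\,ds+o(1),
\]
where $\delta_{P,t}$ is the function of Section~\ref{sec:necks} at $P$. For a weak-$*$ limit $\delta$, Proposition~\ref{prop:convex} gives $\int\chi''\delta=-\int\chi'\delta'\leq0$. With \eqref{eq:gradients}, we conclude that
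\begin{equation}\label{eq:oL}
 \int\chi_t|\fa|^2=o(L).
\end{equation}

\smallskip\noindent\emph{A test function of linear growth.}
Fix a connected compact domain $\Omega\subset U$ with smooth boundary, and an area form on it. Let $M_\mu=M_\mu(t)$ be a median of $S_\mu$ on $\Omega$. Following the truncation method of \cite{BG89}, take
\[
 \gamma(v)=\sum_\mu\int_{-\infty}^{v}\bigl(1+(v'-M_\mu)^2\bigr)^{-3/4}dv' .
\]
Then $0\leq\gamma\leq C$, whatever the medians are. By \eqref{eq:gradients}, $|d\tr\Gamma(S)|\leq C|\fa|$. Multiplying \eqref{eq:identity} by $\chi_t^2$ and integrating by parts, we obtain
\[
 \int\chi_t^2R_\gamma\leq C\int_{X_t}|K_t(k_t)|
 +C\Bigl(\int|d\chi_t|^2\Bigr)^{1/2}\Bigl(\int\chi_t|\fa|^2\Bigr)^{1/2}.
\]
The right side tends to zero by Lemma~\ref{lem:approx} and \eqref{eq:oL}. Hence $\int_\Omega R_\gamma\to0$.

The function
\[
 v_\mu=\int_0^{S_\mu-M_\mu}(1+v^2)^{-3/8}dv
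\]
has median zero, and $|dv_\mu|^2\leq CR_\gamma$ by \eqref{eq:gradients}. The Sobolev--Poincar\'e inequality gives $\|v_\mu\|_{L^6(\Omega)}\to0$. With $\omega=1+\max_\mu|S_\mu-M_\mu|$, it follows that $\int_\Omega\omega^{3/2}\leq C$.

Finally, for $u=S_\mu-S_\nu$ we have
\[
 |\gamma(S_\mu)-\gamma(S_\nu)|\geq c\,\omega^{-3/2}\min\{1,|u|\},\qquad
 \min\{1,|u|\}\coth(|u|/4)\geq1 .
\]
Thus $R_\gamma\geq c\,\omega^{-3/2}|\fa|^2$. The Cauchy--Schwarz inequality gives $\int_\Omega|\fa|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The split case.}
Consider the isometries
\[
 u_t=e^{-S/2}\iota_t\colon(\cQ,h_\infty)\longrightarrow(E|_U,h_t).
\]
Since $\pi_i$ is $k_t$-self-adjoint and $|e^{u/2}-1|\leq|e^{u/2}-e^{-u/2}|$ for real $u$, a computation in an eigenbasis of $S$ gives
\[
 |e^{S/2}\pi_ie^{-S/2}-\pi_i|_{k_t}\leq|\pi_i-\pi_i^{*h_t}|_{h_t}.
\]
By \eqref{eq:decouple}, $t(e^{S/2}\ths e^{-S/2}-\ths)\to0$ locally uniformly. So the contribution of $\ths$ can be removed from $\fa$. A unitary connection is determined by its $(0,1)$-part. Proposition~\ref{prop:a} and Lemma~\ref{lem:approx} therefore show that
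\begin{equation}\label{eq:L1}
 u_t^*\mathbf c_t\longrightarrow(\nabla_\infty,\Phi,\psi_\infty)\quad\text{in }L^1_{\mathrm{loc}}(U).
\end{equation}

Suppose that $\mathbf c_{t_n}$ converges smoothly to a triple $\mathbf c'$ on a Hermitian bundle $E'$. Composing $u_{t_n}$ with the isometries which realize this convergence, we get isometries $v_n\colon\cQ\to E'$. By \eqref{eq:L1}, their covariant derivatives for the two limiting connections tend to zero in $L^1_{\mathrm{loc}}$. By Rellich's theorem, a subsequence converges almost everywhere to a parallel, hence smooth, isometry. Again by \eqref{eq:L1}, it intertwines the other two members of the triples. Thus $\mathbf c'\simeq\Gr(E,\theta)$.

To pass from subsequences to the whole family, note that all Hermitian bundles of rank $r$ on the open surface $U$ are trivial. Let $\mathcal X$ be the space of triples on the trivial bundle, with the $C^\infty_{\mathrm{loc}}$ topology, modulo unitary gauge transformations. Gauge transformations relating two convergent sequences of connections have a convergent subsequence. Hence $\mathcal X$ is Hausdorff. The space of triples is metrizable and the quotient map is open, so convergence in $\mathcal X$ is convergence in our sense. By Proposition~\ref{prop:compact}, the whole family converges to $\Gr(E,\theta)$. This proves (2).

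\smallskip\noindent\emph{Descent.}
For general $(E,\theta)$, let $X'\to X$ be the Galois cover given by the splitting field of the characteristic polynomial, with group $G$. It is unramified over $U$. The pullback of $h_t$ is harmonic, so the pullback of $(E,\theta)$ is a direct sum of split stable Higgs bundles of degree zero. Harmonic metrics on such a sum are unique up to Higgs automorphisms. By the split case, the pullbacks of $\mathbf c_t$ converge to a triple $\mathbf c'$. The estimates \eqref{eq:decouple} descend to $U$, so every sequence $t_n\to\infty$ still has a subsequence along which $\mathbf c_t$ converges.

Let $H$ be the group of automorphisms of $\mathbf c'$ which cover elements of $G$. It is a compact Lie group, since its elements are isometries preserving a connection. Every subsequential limit of $\mathbf c_t$ is the quotient of $\mathbf c'$ by a homomorphism $G\to H$ lifting the deck transformations. Homomorphisms from a finite group to $H$ form finitely many classes under conjugation by the identity component \cite{Wei64}, and conjugate lifts have isomorphic quotients. So there are only finitely many subsequential limits in $\mathcal X$.

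Choose disjoint open neighborhoods of them. For large $t$, the class of $\mathbf c_t$ lies in their union. By stability and the implicit function theorem, it depends continuously on $t$. It therefore stays in one neighborhood, so there is only one subsequential limit. This proves (1).
\end{proof}

\end{document}
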